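# Isotropic Gaussian random fields on the sphere: Uniformly bounded Karhunen–Loève bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Karhunen–Loève basis of an isotropic Gaussian random field on a sphere consists of spherical harmonics and can be chosen freely within each degree. It is shown that on every sphere of odd dimension this basis can be chosen uniformly bounded. In particular, there are compact manifolds of positive curvature with a uniformly bounded orthonormal basis of Laplace eigenfunctions. On the two-dimensional sphere, a uniformly bounded orthonormal basis is constructed in which every function contains only two degrees $\ell$ and $\ell+2$. The proofs combine Gaussian beams with local cosine bases and an averaging procedure of Olevskii. Finally, series expansions of isotropic fields with optimal summability in the maximum norm are derived.

## 1. Introduction

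Isotropic Gaussian random fields (GRFs) on the sphere $\mathbb S^{d-1}$ are analyzed and simulated through their Karhunen–Loève expansions in spherical harmonics. Lang and Schwab (2015) related the decay of the angular power spectrum to sample regularity and to the error of truncated expansions. When such a field enters a partial differential equation as a coefficient, the maximum norms of the individual terms become important, since their summability determines convergence rates of numerical methods [see, e.g., Graham et al. (2015)]. It is therefore often assumed that the Karhunen–Loève basis is uniformly bounded. The usual spherical harmonics violate this assumption by a power of the degree. However, any orthonormal basis of each space $\mathcal H_\ell$ of harmonics of degree $\ell$ is a Karhunen–Loève basis. The purpose of this paper is to find a bounded one.

The question has a longer history in analysis and in spectral geometry, where Toth and Zelditch (2002) asked whether uniformly bounded eigenfunctions characterize flat manifolds. Random bases of $\mathcal H_\ell$ are bounded by $C\sqrt{\log\ell}$ [Burq and Lebeau (2013), improving VanderKam (1997)]. On spheres of odd dimension, Ryll and Wojtaszczyk (1983) found one bounded harmonic in every degree, which is a holomorphic polynomial. Bourgain (1985, 2016) constructed bounded orthonormal bases of the homogeneous holomorphic polynomials on $\mathbb S^3$ and $\mathbb S^5$. In higher dimensions, Shiffman (2015) obtained a positive proportion of such a basis, and Marzo and Ortega-Cerdà (2015) obtained any proportion less than one. The holomorphic polynomials form only a small part of $\mathcal H_\ell$: their dimension is of the order of the square root of $\dim\mathcal H_\ell$. To the best of our knowledge, no bound better than $\sqrt{\log\ell}$ was known for a complete basis on any sphere of dimension at least two.

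Specifically, we prove that for every even $d$ each space $\mathcal H_\ell$ on $\mathbb S^{d-1}$ has a real orthonormal basis bounded by a constant that depends only on $d$ (Theorem 5.4). So every isotropic GRF on a sphere of odd dimension has a uniformly bounded Karhunen–Loève basis, and the existence of a bounded eigenbasis does not imply flatness. On $\mathbb S^2$ we prove the same statement for $\mathcal H_\ell\oplus\mathcal H_{\ell+2}$ (Theorem 4.3). We do not settle the case of a single degree on spheres of even dimension. On $\mathbb S^2$, even the existence of one bounded sequence of normalized harmonics appears to be open; see Han (2022) for a conditional construction.

Several ingredients are borrowed. Mixing localized functions by a matrix with flat entries is the method of Shiffman (2015) and Marzo and Ortega-Cerdà (2015). The matrices of Olevskii (1975) reduce a uniform bound to a bound on average, as in Ovsepian and Pełczyński (1975). The local cosine bases of Coifman and Meyer (1991), like the Wilson bases of Daubechies, Jaffard and Journé (1991), are orthonormal and yet concentrated at boundedly many points of phase space. Our contribution is to transplant these bases to the space of great circles, to sort the resulting beams into few families of bounded overlap, and to control what is left over at every point of the sphere.

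The paper is organized as follows. In Section 2 we fix the setting and reduce the problem to an average bound. Gaussian beams are introduced in Section 3. Section 4 contains the construction on $\mathbb S^2$, and Section 5 contains the one on spheres of odd dimension. Consequences for expansions of isotropic GRFs and their truncation are collected in Section 6.

## 2. Isotropic Gaussian random fields and their bases

Let $d\ge3$ and $k:=d-2$. We equip $\mathbb S^{d-1}\subset\mathbb R^d$ with the normalized surface measure, and $\|\cdot\|_2$ and $\langle\cdot,\cdot\rangle$ refer to this measure. The real space $\mathcal H_\ell$ has dimension $h(\ell,d)\simeq(\ell+1)^k$. Constants in $\lesssim$ and $\simeq$ depend only on $d$ unless stated otherwise. The product $z\cdot w=\sum z_iw_i$ is bilinear, also for complex vectors.

A centered isotropic GRF $T$ has a covariance operator $Q$ that acts on $\mathcal H_\ell$ as multiplication by a number $A_\ell\ge0$, the *angular power spectrum*. For any orthonormal bases $(S_{\ell m})_m$ of the spaces $\mathcal H_\ell$, it has the Karhunen–Loève expansion
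$$T=\sum_{\ell=0}^\infty\sqrt{A_\ell}\sum_{m=1}^{h(\ell,d)}X_{\ell m}S_{\ell m}\tag{2.1}$$
with independent standard normal $X_{\ell m}$; see Lang and Schwab (2015), Sections 2 and 5.

For a finite-dimensional space $E$ of real continuous functions we set
$$\mathfrak c(E):=\min\sum_j\|f_j\|_\infty^2,\qquad K_E(x):=\sum_jf_j(x)^2,$$
where the minimum is over the orthonormal bases $(f_j)$ of $E$. The function $K_E$ does not depend on the basis, and $K_{\mathcal H_\ell}=h(\ell,d)$ by the addition theorem. The quantity $\mathfrak c$ is subadditive under orthogonal sums. Our first lemma shows that it suffices to estimate it.

**Lemma 2.1.** *If $\mathfrak c(E)\le A\dim E$, then $E$ has an orthonormal basis bounded by $10\sqrt A$.*

*Proof.* Let $D=\dim E$ and let $(f_j)$ be a minimizing basis. We call $f_j$ large if $\|f_j\|_\infty^2>8A$, and small otherwise. For large $f_j$ we choose a power of two $n_j$ with
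$$\frac{\|f_j\|_\infty^2}{8A}\le n_j<\frac{\|f_j\|_\infty^2}{4A}.$$
Then $\sum n_j\le D/4$, while at least $7D/8$ functions are small. So we can assign $n_j-1$ small functions to each large $f_j$ without using any of them twice.

To each such set we apply the orthogonal Haar matrix of order $n_j=2^s$, pairing $f_j$ with the constant column. Every row has the entry $n_j^{-1/2}$ in that column. Its other nonzero entries are $\pm2^{-i/2}$, one for each $i=1,\dots,s$. The new functions are therefore bounded by $\sqrt{8A}\,(1+\sum_{i\ge1}2^{-i/2})<10\sqrt A$. $\square$

**Lemma 2.2.** *Let an orthonormal basis of $E$ be divided into $J$ groups such that $\sum|w(x)|\le M$ for every $x$, where the sum is over any one group. Then $\mathfrak c(E)\le2JM^2$.*

*Proof.* To a group with $n$ elements we apply the orthogonal matrix with entries $n^{-1/2}(\cos+\sin)(2\pi ij/n)$. This gives $n$ functions bounded by $\sqrt{2/n}\,M$. $\square$

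For $\ell\ge2$ we fix a $1/(4\ell)$-net $\mathcal X_\ell\subset\mathbb S^{d-1}$ with $O(\ell^{d-1})$ points. By Bernstein's inequality on great circles, every polynomial $P$ of degree at most $2\ell$ satisfies $\|P\|_\infty\le2\max_{\mathcal X_\ell}|P|$.

**Lemma 2.3.** *If $E\subset\mathcal H_\ell$ and $\ell\ge2$, then $\mathfrak c(E)\lesssim\log\ell\cdot\max_{x\in\mathcal X_\ell}K_E(x)$.*

*Proof.* Let $D=\dim E$ and choose the basis at random according to Haar measure. Each element $f$ is uniform on the unit sphere of $E$, so that $\mathbb P(|f(x)|>t)\le2\exp(-Dt^2/(2K_E(x)))$. A union bound over the net gives $\mathbb E\|f\|_\infty^2\lesssim D^{-1}\log\ell\cdot\max_{\mathcal X_\ell}K_E$. We sum over the $D$ elements. $\square$

## 3. Gaussian beams

Let $\Gamma$ be the set of great circles, identified with the two-dimensional subspaces of $\mathbb R^d$. It is a compact homogeneous manifold of dimension $2k$. With the orthogonal projections $P_\gamma$ we set
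$$\rho(\gamma,\gamma'):=\|P_\gamma-P_{\gamma'}\|,\qquad\delta(x,\gamma):=|x-P_\gamma x|.$$
Then $|\delta(x,\gamma)-\delta(x,\gamma')|\le\rho(\gamma,\gamma')$ for $x\in\mathbb S^{d-1}$.

If $z\in\mathbb C^d\setminus\{0\}$ and $z\cdot z=0$, then $B_z(x):=(z\cdot x)^\ell$ is a complex harmonic of degree $\ell$. The vectors $\operatorname{Re}z$ and $\operatorname{Im}z$ are orthogonal, have equal length and span a great circle $\gamma$. We call $B_z/\|B_z\|_2$ a *normalized beam along* $\gamma$. It is determined by $\gamma$ up to a unimodular factor and complex conjugation.

**Lemma 3.1.** *Let $\ell\ge1$ and $N_\ell:=\ell!\,\Gamma(d/2)/\Gamma(\ell+d/2)\simeq\ell^{-k/2}$. Then*
$$\langle B_z,B_w\rangle=N_\ell\,(z\cdot\bar w/2)^\ell.\tag{3.1}$$
*Normalized beams $b,b'$ along $\gamma,\gamma'$ satisfy*
$$|b(x)|\lesssim\ell^{k/4}e^{-\ell\delta(x,\gamma)^2/2},\qquad|\langle b,b'\rangle|\le e^{-\ell\rho(\gamma,\gamma')^2/4}.\tag{3.2}$$
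*The reproducing kernel of $\mathcal H_\ell$ at $x$ is*
$$Z_x=h(\ell,d)\int B_{x+iy}\,dy,\tag{3.3}$$
*where $y$ is uniformly distributed on the unit sphere of $x^\perp$.*

*Proof.* For a standard Gaussian vector $X$, Wick's formula gives $\mathbb E(z\cdot X)^\ell(\bar w\cdot X)^\ell=\ell!\,(z\cdot\bar w)^\ell$. Division by $\mathbb E|X|^{2\ell}$ yields (3.1).

If $\operatorname{Re}z$ and $\operatorname{Im}z$ are unit vectors, then $|z\cdot x|^2=1-\delta(x,\gamma)^2$. For two such vectors $z,w$ and the principal angles $\theta_1\le\theta_2$ between their planes, we have $\rho=\sin\theta_2$ and
$$|z\cdot\bar w|/2\le(\cos\theta_1+\cos\theta_2)/2\le1-\rho^2/4.$$
This proves (3.2). The integral in (3.3) is a harmonic of degree $\ell$ that is invariant under the rotations fixing $x$ and equals one at $x$. This proves (3.3). $\square$

We denote by $\mu_x$ the distribution of the great circle spanned by $x$ and $y$ in (3.3). Since $y$ ranges over a sphere of dimension $k$, every ball of radius $s$ in $\Gamma$ has $\mu_x$-measure $O(s^k)$.

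## 4. Bounded bases on the two-dimensional sphere

In this section $d=3$. We construct a basis of $\mathcal H_{\ell-1}\oplus\mathcal H_{\ell+1}$ and may assume that $\ell$ is large. Every unit vector of this space is bounded by $\sqrt{4\ell+2}$, so a bounded number of functions contributes only $O(\ell)$ to $\mathfrak c$.

Let $Y_{\ell m}(\vartheta,\varphi)$ be the usual complex spherical harmonics, scaled to have norm one, with $\overline{Y_{\ell m}}=(-1)^mY_{\ell,-m}$. With $\alpha_{\ell m}^2:=(\ell^2-m^2)/(4\ell^2-1)$ they satisfy the classical recurrences
$$x_3Y_{\ell m}=\alpha_{\ell+1,m}Y_{\ell+1,m}+\alpha_{\ell m}Y_{\ell-1,m},$$
$$U_m:=\sin\vartheta\,\partial_\vartheta Y_{\ell m}=\ell\alpha_{\ell+1,m}Y_{\ell+1,m}-(\ell+1)\alpha_{\ell m}Y_{\ell-1,m}.$$
We set $\beta_m^2:=\alpha_{\ell+1,m}^2+\alpha_{\ell m}^2\simeq(\ell+1-|m|)/\ell$ and
$$G_m:=\frac{x_3Y_{\ell m}}{\beta_m}\quad(|m|\le\ell),\qquad F_m:=\frac{\alpha_{\ell m}Y_{\ell+1,m}-\alpha_{\ell+1,m}Y_{\ell-1,m}}{\beta_m}\quad(|m|<\ell).$$
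Together with $Y_{\ell+1,\pm(\ell+1)}$, these functions form an orthonormal basis of the complexification of $\mathcal H_{\ell-1}\oplus\mathcal H_{\ell+1}$. Let $E_F$ and $E_G$ be the spaces of real functions in the spans of the $F_m$ and of the $G_m$.

**Lemma 4.1.** *We have $\mathfrak c(E_F)\lesssim\ell$.*

*Proof.* The function $y(\vartheta):=Y_{\ell m}(\vartheta,0)$ solves $(\sin\vartheta\,\partial_\vartheta)^2y+qy=0$, where $q=\ell(\ell+1)\sin^2\vartheta-m^2$. Therefore $S:=(\sin\vartheta\,y')^2+qy^2$ satisfies $S(0)=0$ and $S'=q'y^2$. On $[0,\pi/2]$ we obtain with the Cauchy–Schwarz inequality that
$$S\le2\ell(\ell+1)\int_0^{\pi/2}\cos\vartheta\;y^2\sin\vartheta\,d\vartheta\le2\ell(\ell+1)\beta_m.$$
Where $q\ge0$, this bounds $|U_m|^2$. On the interval next to the pole where $q<0$, the equation shows that $y$ and $y'$ have the same sign and that $|\sin\vartheta\,y'|$ increases, so the bound holds there as well. By symmetry in the equator, $\|U_m\|_\infty\lesssim\ell\beta_m^{1/2}$.

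For $|m|<\ell$ the recurrences give
$$\langle U_m,F_m\rangle=(2\ell+1)\alpha_{\ell m}\alpha_{\ell+1,m}/\beta_m\simeq\ell\beta_m.$$
An integration by parts gives $|\langle U_m,x_3Y_{\ell m}\rangle|\le1$, that is, $|\langle U_m,G_m\rangle|\le\beta_m^{-1}$. Since $U_m$ lies in the span of $F_m$ and $G_m$, and $\|G_m\|_\infty\lesssim\sqrt\ell$, we conclude that
$$\|F_m\|_\infty^2\lesssim\beta_m^{-1}+\ell^{-1}\beta_m^{-4}.$$
The sum over $m$ is $O(\ell)$. The functions $F_0$, $\sqrt2\operatorname{Re}F_m$ and $\sqrt2\operatorname{Im}F_m$ with $m>0$ form an orthonormal basis of $E_F$, which proves the claim. $\square$

For $E_G$ we use the discrete local cosine bases [see Mallat (2009), Section 8.4]. Let $\chi$ be smooth, with $\chi(t)=0$ for $t\le-1$ and $\chi(t)^2+\chi(-t)^2=1$. Divide $[-\ell-\frac12,\ell+\frac12]$ into blocks whose endpoints are half-integers. Give each endpoint $a$ a radius $\eta_a$, with radius zero at the two ends, such that $\eta_a+\eta_{a+n}\le n$ for every block $[a,a+n]$. Set
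$$g(m):=\chi\Big(\frac{m-a}{\eta_a}\Big)\chi\Big(\frac{a+n-m}{\eta_{a+n}}\Big),$$
where radius zero means a sharp cutoff. Then the vectors
$$c(m)=\sqrt{2/n}\;g(m)\cos(\omega(m-a)),\qquad\omega=\pi(j+\tfrac12)/n,\quad0\le j<n,\tag{4.1}$$
taken over all blocks, form an orthonormal basis of $\mathbb R^{2\ell+1}$.

**Lemma 4.2.** *We have $\mathfrak c(E_G)\lesssim\ell$.*

*Proof.* We choose the endpoints $\pm(\ell+\frac12-p^2)$ with radii $p/2$, for $p=0,\dots,\lfloor\sqrt\ell\rfloor-1$. The two outermost blocks at each end carry a bounded number of functions, and we leave them aside. For every other block, including the central one, both radii are comparable to $n$, and $\ell-|m|\simeq n^2$ on the support of $g$.

The functions $w=\sum_mc(m)G_m$ form an orthonormal basis of the span of the $G_m$. Complex conjugation replaces $c(m)$ by $(-1)^mc(-m)$. Up to sign, this is the vector (4.1) of the reflected block with frequency $\pi-\omega$. So conjugation permutes the basis up to signs. Taking real and imaginary parts gives an orthonormal basis of $E_G$ and changes the sums in Lemma 2.2 by a bounded factor. It is thus sufficient to divide the functions $w$ into $O(\sqrt\ell)$ groups with $\sum|w|\lesssim\ell^{1/4}$.

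We first represent $w$ by beams. For $\iota\in(0,\pi)$ let
$$\pi_\iota(m):=\binom{2\ell}{\ell+m}\cos^{2(\ell+m)}(\iota/2)\sin^{2(\ell-m)}(\iota/2),\qquad b_{\iota,\phi}:=\sum_m\sqrt{\pi_\iota(m)}\,e^{-im\phi}\,Y_{\ell m}.$$
By the generating function of the associated Legendre functions, $b_{\iota,\phi}$ is a normalized beam. Its great circle $\gamma_{\iota,\phi}$ crosses the equator at longitude $\phi+\pi/2$ with inclination $\iota$.

For a given block we choose $\iota$ such that $\ell\cos\iota$ is its midpoint. Then $\sin\iota\simeq n/\sqrt\ell\simeq\beta_m$ on the support of $g$, and the inclinations of different blocks are $c\ell^{-1/2}$-separated. Extend $\pi_\iota$ to real $m$ by the Gamma function. By Stirling's formula, $\pi_\iota\simeq1/n$ on the support of $g$. The first derivative of $\log\pi_\iota$ is $O(1/n)$ there, and for $j\ge2$ the $j$th derivative is $O((\ell-|m|)^{1-j})=O(n^{-j})$. Hence $f:=g/(\beta_m\sqrt{\pi_\iota})$ has $j$th differences $O(\sqrt{\ell/n}\;n^{-j})$ for $j\le4$. Summation by parts gives
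$$f(m)=\int_{-\pi}^\pi\hat f(\phi)e^{-im\phi}\,d\phi,\qquad|\hat f(\phi)|\lesssim\sqrt{\ell/n}\;n(1+n|\phi|)^{-4}.$$
Inserting this into the definition of $w$, we obtain
$$w=\frac{x_3}{\sqrt{2n}}\sum_\pm e^{\mp i\omega a}\int_{-\pi}^\pi\hat f(\phi)\,b_{\iota,\phi\mp\omega}\,d\phi.$$
A change of longitude by $\phi$ changes $\sqrt\ell\,\delta(x,\gamma_{\iota,\cdot})$ by at most $\sqrt\ell\sin\iota\,|\phi|\lesssim n|\phi|$. So (3.2) implies for every $\omega_0$ with $|\omega-\omega_0|\le2/n$ that
$$|w(x)|\lesssim\ell^{1/4}\,\frac{|x_3|}{\sin\iota}\sum_\pm\big(1+\sqrt\ell\,\delta(x,\gamma_{\iota,\pm\omega_0})\big)^{-3}.\tag{4.2}$$

For integers $s,i\ge0$ we form the group of all $w$ with $2^s\le n<2^{s+1}$ and $i2^{-s}\le\omega<(i+1)2^{-s}$. There are $O(\sum2^s)=O(\sqrt\ell)$ nonempty groups. Each contains at most one function from each of $O(2^s)$ blocks.

Fix a group and a sign, and set $\omega_0=i2^{-s}$. The circles $\gamma_{\iota,\pm\omega_0}$ pass through a common point of the equator. Let $(t,\iota_0)$ be polar coordinates of $x$ about this point. Then
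$$x_3=\sin t\sin\iota_0,\qquad\delta_\iota:=\delta(x,\gamma_{\iota,\pm\omega_0})=|\sin t\,\sin(\iota-\iota_0)|.$$
It follows that
$$\frac{|x_3|}{\sin\iota}\le|\sin t|+\frac{\delta_\iota}{\sin\iota}\lesssim|\sin t|+2^{-s}\sqrt\ell\,\delta_\iota.$$
The sum of (4.2) over the group is therefore bounded by a multiple of
$$\ell^{1/4}\Big(|\sin t|\sum_\iota\big(1+\sqrt\ell\,|\sin t\,\sin(\iota-\iota_0)|\big)^{-3}+\sum_\iota2^{-s}\Big)\lesssim\ell^{1/4},$$
where we used the separation of the inclinations. Lemma 2.2 completes the proof. $\square$

**Theorem 4.3.** *There is an absolute constant $C$ such that, for every $\ell\in\mathbb N_0$, the space $\mathcal H_\ell\oplus\mathcal H_{\ell+2}$ on $\mathbb S^2$ has a real orthonormal basis bounded by $C$. Consequently, $L^2(\mathbb S^2)$ has a uniformly bounded orthonormal basis in which every function contains at most two degrees.*

*Proof.* Lemmas 4.1 and 4.2 give $\mathfrak c(\mathcal H_{\ell-1}\oplus\mathcal H_{\ell+1})\lesssim\ell$, and Lemma 2.1 applies. The spaces $\mathcal H_\ell\oplus\mathcal H_{\ell+2}$ with $\ell\equiv0,1\pmod4$ decompose $L^2(\mathbb S^2)$. $\square$

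## 5. Bounded bases on spheres of odd dimension

From here on $d\ge4$ is even, so that $k$ is even. We assume that $\ell$ is large, and write $O(\ell^{-\infty})$ for quantities that are $O(\ell^{-N})$ for every $N$, with constants depending on $N$ and $d$.

In the previous section the great circles of one group met at a common point, and the factor $x_3$ compensated for their overlap. In odd dimension there are large families of great circles that do not meet, as in the Hopf fibration. We use a local version of this fact.

The planes near $\gamma_0\in\Gamma$ are graphs of linear maps $L:\gamma_0\to\gamma_0^\perp$. On the set $\|L\|\le1$ the distance $\rho$ is equivalent to $\|L-L'\|$. For $x=p+y$ with $p\in\gamma_0$ and $y\in\gamma_0^\perp$ we have
$$|y-Lp|/\sqrt2\le\delta(x,\operatorname{graph}L)\le|y-Lp|.\tag{5.1}$$

**Lemma 5.1.** *Let $0<s\le1$. Every $s$-separated subset of $\Gamma$ can be divided into $O(s^{-k})$ classes with the following property. For all $x\in\mathbb S^{d-1}$ and $K\ge1$, each class contains at most $C(K,d)$ circles with $\delta(x,\gamma)\le Ks$.*

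*Proof.* Finitely many graph charts cover $\Gamma$, so we may work in one of them. We identify $\gamma_0$ with $\mathbb C$ and $\gamma_0^\perp$ with $\mathbb C^{k/2}$, and split $L=L^++L^-$ into its complex linear and antilinear parts. The maps $L^-$ range over a bounded set of real dimension $k$. We divide this set into $O(s^{-k})$ pieces of diameter at most $s$, and these define the classes.

If $Ks\ge1/4$, the claim follows from the separation alone. Otherwise let $L_1,L_2$ belong to one class, with both graphs within distance $Ks$ of $x=p+y$. Then (5.1) gives $|p|\ge1/4$ and $|(L_1-L_2)p|\lesssim Ks$. A complex linear map on $\mathbb C$ satisfies $|L^+p|=\|L^+\|\,|p|$. Hence $\|L_1-L_2\|\lesssim Ks$, and the separation bounds the number of such maps. $\square$

Our next step is to transplant an orthonormal basis of $L^2(\mathbb R^k)$ to a small neighborhood of a great circle. For $v\in\mathbb C^k$ consider the Gaussians
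$$\Psi_v(t):=\pi^{-k/4}\exp\big(-|t|^2/2+\sqrt2\,t\cdot v-v\cdot v/2-|v|^2/2\big),\qquad t\in\mathbb R^k.$$
The function $\Psi_v$ has position $\sqrt2\operatorname{Re}v$ and frequency $\sqrt2\operatorname{Im}v$. We recall that
$$\langle\Psi_v,\Psi_w\rangle=e^{v\cdot\bar w-|v|^2/2-|w|^2/2},\qquad\phi=\pi^{-k}\int_{\mathbb C^k}\langle\phi,\Psi_v\rangle\Psi_v\,dv\quad\text{for }\phi\in L^2(\mathbb R^k).$$
By Coifman and Meyer (1991), there is $g\in C_c^\infty(\mathbb R)$ such that the functions
$$\sqrt2\,g(t-j)\cos\big(\pi(m+\tfrac12)(t-j)\big),\qquad(j,m)\in\mathbb Z\times\mathbb N_0,$$
form an orthonormal basis of $L^2(\mathbb R)$. We take tensor products, indexed by $\nu=(j_i,m_i)_{i\le k}$, and apply the time-frequency shift by $c\in\mathbb C^k$. This gives an orthonormal basis $(\phi_{c,\nu})_\nu$ of $L^2(\mathbb R^k)$. Let $V_\nu$ be the set of the $2^k$ points with coordinates $(j_i\pm\mathrm i\pi(m_i+\frac12))/\sqrt2$. Integration by parts gives, for every $N$,
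$$|\langle\phi_{c,\nu},\Psi_v\rangle|\le C_N\sum_{v_0\in c+V_\nu}(1+|v-v_0|)^{-N}.\tag{5.2}$$

Let $e_1,\dots,e_d$ be an orthonormal frame, and identify $\mathbb R^k$ with the span of $e_3,\dots,e_d$. For $u\in\mathbb C^k$ we set
$$z(u):=(e_1+\mathrm ie_2)+2u-(u\cdot u)(e_1-\mathrm ie_2).$$
Then $z(u)\cdot z(u)=0$, and
$$z(u)\cdot\overline{z(u')}/2=1+2u\cdot\overline{u'}+(u\cdot u)\overline{(u'\cdot u')}.\tag{5.3}$$
For small $u$, the plane of $z(u)$ is the graph of the map
$$e_1\cos t+e_2\sin t\;\mapsto\;2\operatorname{Re}(e^{-\mathrm it}u)+O(|u|^2).\tag{5.4}$$
So $u$ is a bi-Lipschitz coordinate on $\Gamma$ near the plane of $e_1,e_2$, with constants independent of the frame.

Let $U$ be a unitary matrix whose first $k/2$ columns are $(e_{2j+1}+\mathrm ie_{2j+2})/\sqrt2$, $j=1,\dots,k/2$. We split $v=(v',v'')$ and $\nu=(\nu',\nu'')$ into their first and last $k/2$ coordinates. Since $U(v',0)\cdot U(v',0)=0$, we have
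$$|\operatorname{Re}(e^{-\mathrm it}U(v',0))|=|v'|/\sqrt2\qquad\text{for all }t.\tag{5.5}$$
Let $\gamma[v]$ be the great circle of $z(Uv/\sqrt{2\ell})$. We define
$$b_v:=N_\ell^{-1/2}e^{-|v|^2/2}B_{z(Uv/\sqrt{2\ell})},\qquad\Phi\phi:=\pi^{-k}\int_{\mathbb C^k}\langle\phi,\Psi_v\rangle\,b_v\,dv,\qquad w_{c,\nu}:=\Phi\phi_{c,\nu}.$$
Finally, we fix the scales
$$r:=\ell^{1/(6k+12)},\qquad R:=r^2.$$
We write $\mathcal Q(a)$ for the cube $\{|\operatorname{Re}v_i|,|\operatorname{Im}v_i|<a\text{ for all }i\}$, and let $I$ be the set of indices $\nu$ with $V_\nu\subset\mathcal Q(R-r)$. By the symmetry of the cube, $V_\nu$ is disjoint from $\mathcal Q(R-r)$ if $\nu\notin I$.

**Lemma 5.2.** *Let $|c|\lesssim r^3$ and $\nu,\tilde\nu\in I$. Then the following statements hold, uniformly in the frame and in $c$.*

1. *Up to a uniform error $O(\ell^{-\infty})$, the function $w_{c,\nu}$ is an integral of normalized beams along the circles $\gamma[v]$, $v\in c+\mathcal Q(R-r/2)$, against a density with bounded $L^1$ norm.*
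2. *We have $\langle w_{c,\nu},w_{c,\tilde\nu}\rangle=\delta_{\nu\tilde\nu}+O(r^{12}/\ell)$ and $\langle w_{c,\nu},\overline{w_{c,\tilde\nu}}\rangle=O(\ell^{-\infty})$.*
3. *For $v\in c+\mathcal Q(R-2r)$, the function $b_v/\|b_v\|_2$ is within $L^2$ distance $O(\ell^{-\infty})$ of the span of $(w_{c,\nu})_{\nu\in I}$.*
4. *For fixed $\nu''$ and all $x$, we have $\sum_{\nu':(\nu',\nu'')\in I}|w_{c,\nu}(x)|\lesssim\ell^{k/4}$.*

*Proof.* By (3.1) and (5.3), every $v\in\mathbb C^k$ satisfies
$$\|b_v\|_2^2\le e^{-|v|^2}\big(1+|v|^2/(2\ell)\big)^{2\ell}\le1.$$
So $b_v$ is a normalized beam times a factor at most one, and (5.2) gives statement 1.

For $|v|,|w|\lesssim r^3$, the same formulas give
$$\langle b_v,b_w\rangle=\langle\Psi_v,\Psi_w\rangle\big(1+O(r^{12}/\ell)\big).\tag{5.6}$$
Moreover $\langle b_v,\overline{b_w}\rangle=O(\ell^{-\infty})$, because $z(u)\cdot z(u')=O(|u|^2+|u'|^2)$. We insert these estimates into the double integrals for the inner products. With $\Psi_v$ in place of $b_v$, the first of these integrals equals $\langle\phi_{c,\nu},\phi_{c,\tilde\nu}\rangle$. This proves statement 2.

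The function $e^{|v|^2/2}b_v$ is a holomorphic polynomial in $v$. The reproducing property of the kernel $e^{v\cdot\bar w}$ therefore shows that $\Phi\Psi_v=b_v$ exactly. By (5.2), the expansion of $\Psi_v$ in the basis $(\phi_{c,\nu})$ converges absolutely in the norm $\int|\langle\cdot,\Psi_w\rangle|\,dw$, in which $\Phi$ is bounded. Hence
$$b_v=\sum_\nu\langle\Psi_v,\phi_{c,\nu}\rangle\,w_{c,\nu}.$$
If $v\in c+\mathcal Q(R-2r)$, the centers $c+V_\nu$ with $\nu\notin I$ have distance at least $r$ from $v$. These terms contribute $O(\ell^{-\infty})$. Since $\|b_v\|_2\ge1/2$ by (5.6), statement 3 follows.

For statement 4 we write $x=\lambda(e_1\cos t+e_2\sin t)+y$ with $y\in\mathbb R^k$ and $\lambda\ge0$. If $\lambda<1/2$, all terms are $O(\ell^{-\infty})$. Otherwise (5.1) and (5.4) give for $|v|\lesssim r^3$ that
$$\sqrt\ell\,\delta(x,\gamma[v])\ge\frac1{\sqrt2}\big|\sqrt\ell\,y-\sqrt2\lambda\operatorname{Re}(e^{-\mathrm it}Uv)\big|-O(1).$$
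Together with (3.2) and (5.2), this yields
$$|w_{c,\nu}(x)|\lesssim\ell^{k/4}\sum_{v\in c+V_\nu}\big(1+|\sqrt\ell\,y-\sqrt2\lambda\operatorname{Re}(e^{-\mathrm it}Uv)|\big)^{-k-1}+O(\ell^{-\infty}).$$
When $\nu''$ is fixed and $\nu'$ varies, $v''$ takes $2^{k/2}$ values and $v'$ runs through a subset of a translated lattice, each point once. By (5.5), the points $\sqrt2\lambda\operatorname{Re}(e^{-\mathrm it}Uv)$ belonging to one value of $v''$ are uniformly separated in $\mathbb R^k$. So the sum is bounded. $\square$

By a *box* we mean the choice of a frame and of a center $c$ with $|c|\lesssim r^3$. Its *image* is $\gamma[c+\mathcal Q(R)]\subset\Gamma$, and its *core* is $\gamma[c+\mathcal Q(R-2r)]$. It is not enough for our purposes that the cores cover most of $\Gamma$. They have to cover most of the circles through each point of the net.

**Lemma 5.3.** *There is a finite family of boxes with pairwise disjoint images such that the complement $W\subset\Gamma$ of their cores satisfies $\mu_x(W)\lesssim1/r$ for all $x\in\mathcal X_\ell$.*

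*Proof.* Let $S:=r^3/\sqrt\ell$, and let $(\gamma_\alpha)$ be an ordered maximal $S$-separated subset of $\Gamma$. For each $\alpha$ we fix a frame whose first two vectors span $\gamma_\alpha$. Independently for each $\alpha$, we choose a radius $t_\alpha$ uniformly in $[S,2S]$ and a uniformly shifted grid of cubes $c+\mathcal Q(R)$ in $\mathbb C^k$.

The open balls $B(\gamma_\alpha,t_\alpha)$ cover $\Gamma$, so the cells
$$\Omega_\alpha:=B(\gamma_\alpha,t_\alpha)\setminus\bigcup_{\beta<\alpha}B(\gamma_\beta,t_\beta)$$
partition it. In the chart of $\gamma_\alpha$ we keep those cubes of the grid whose image is contained in $\Omega_\alpha$. These are our boxes.

The image of a cube has diameter at most $C_0R/\sqrt\ell$ for some constant $C_0$. Let $W_\alpha$ be the set of $\gamma\in B(\gamma_\alpha,3S)$ for which at least one of the following holds:

- $|\rho(\gamma,\gamma_\alpha)-t_\alpha|\le C_0R/\sqrt\ell$;
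- the coordinate $v$ of $\gamma$ in this chart lies within $2r$ of a face of the grid.

If $\gamma\in\Omega_\alpha$ lies in none of the sets $W_\beta$, then its cube is kept and $\gamma$ belongs to the core. Hence $W\subset\bigcup_\alpha W_\alpha$.

For fixed $\gamma$, the probability that $\gamma\in W_\alpha$ is $O(R/r^3+r/R)=O(1/r)$. The balls $B(\gamma_\alpha,3S)$ have bounded overlap. So for fixed $x$, the variables $\mu_x(W_\alpha)$ are independent, each is at most $b=O(S^k)$, and the sum of their expectations is at most $M=C/r$. Chernoff's bound gives
$$\mathbb P\Big(\sum_\alpha\mu_x(W_\alpha)\ge3M\Big)\le e^{-M/b}\le e^{-c\sqrt\ell},$$
since $S^{-k}/r=\ell^{k/2}r^{-3k-1}\ge\sqrt\ell$. The net has only $O(\ell^{d-1})$ points, so some choice works for all of them. $\square$

We can now prove the main result of this paper.

**Theorem 5.4.** *Let $d\ge4$ be even. There is a constant $C_d$ such that, for every $\ell\in\mathbb N_0$, the space $\mathcal H_\ell$ on $\mathbb S^{d-1}$ has a real orthonormal basis $(S_{\ell m})_m$ with*
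$$\|S_{\ell m}\|_\infty\le C_d,\qquad m=1,\dots,h(\ell,d).$$

*Proof.* By Lemma 2.1 it suffices to show that $\mathfrak c(\mathcal H_\ell)\lesssim\ell^k$ for large $\ell$. We take the boxes from Lemma 5.3 and consider the real functions $\sqrt2\operatorname{Re}w_{c,\nu}$ and $\sqrt2\operatorname{Im}w_{c,\nu}$, for all boxes and all $\nu\in I$. Let $E_0\subset\mathcal H_\ell$ be their span, and let $E_1$ be its orthogonal complement in $\mathcal H_\ell$. There are $O(\ell^k)$ such functions, so errors of size $O(\ell^{-\infty})$ can be summed over them.

*Step 1: Orthonormalization.* The images of the boxes are disjoint. Hence the sets $\gamma[c+\mathcal Q(R-r/2)]$ of different boxes have distance at least $c'r/\sqrt\ell$ for a constant $c'>0$. By Lemma 5.2(1) and (3.2), functions from different boxes have inner products $O(\ell^{-\infty})$. Within one box there are $O(R^{2k})$ functions, and Lemma 5.2(2) applies.

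The Gram matrix is therefore $G=\mathrm{Id}+G_1+O(\ell^{-\infty})$, where $G_1$ is block diagonal with respect to the boxes and has absolute row sums
$$O(\eta),\qquad\eta:=R^{2k}r^{12}/\ell=R^{-k}.$$
By the binomial series, $G^{-1/2}$ has the same form. Applying $G^{-1/2}$ gives an orthonormal basis of $E_0$. Each new function differs from the old one by a combination of functions of the same box, with coefficients of absolute sum $O(\eta)$, and by a uniform error $O(\ell^{-\infty})$.

*Step 2: The estimate for $E_0$.* Let $s:=R/\sqrt\ell$. The circles $\gamma[c]$ at the centers of the boxes are separated by a constant multiple of $s$. Lemma 5.1 divides the boxes into $O(s^{-k})$ classes. A group consists of all basis functions that come from one class and have one value of $\nu''$. Since $\nu''$ takes $O(R^k)$ values, the number of groups is
$$O(s^{-k}R^k)=O(\ell^{k/2}).$$

Fix a group and a point $x$. If $K$ is a sufficiently large constant and $\delta(x,\gamma[c])>Ks$, then every circle in the image of that box has distance at least $s$ from $x$. By Lemma 5.2(1) and (3.2), all functions of the box are then $O(\ell^{-\infty})$ at $x$. By Lemma 5.1, only a bounded number of boxes of the class remain.

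Each remaining box contributes $O(\ell^{k/4})$ to the sum of absolute values before orthonormalization, by Lemma 5.2(4). It has $O(R^k)$ functions in the group, so the corrections from Step 1 add $O(R^k\eta\,\ell^{k/4})=O(\ell^{k/4})$. Lemma 2.2 now gives
$$\mathfrak c(E_0)\lesssim\ell^{k/2}\cdot\ell^{k/2}=\ell^k.$$

*Step 3: The estimate for $E_1$.* Let $P$ be the orthogonal projection onto the complexification of $E_1$. It annihilates all $w_{c,\nu}$ and their complex conjugates. By Lemma 5.2(3), every normalized beam $b$ along a circle outside $W$ satisfies $\|Pb\|_2=O(\ell^{-\infty})$.

For $x\in\mathcal X_\ell$ we have $K_{E_1}(x)=\|PZ_x\|_2^2$. We split the integral (3.3) according to whether the circle belongs to $W$. The part outside $W$ is negligible after projection. For the other part, (3.2) and the bound on the $\mu_x$-measure of balls give
$$K_{E_1}(x)\lesssim h(\ell,d)^2N_\ell\int_W\int_\Gamma e^{-\ell\rho(\gamma,\gamma')^2/4}\,d\mu_x(\gamma')\,d\mu_x(\gamma)+O(\ell^{-\infty}).$$
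The inner integral is $O(\ell^{-k/2})$. Thus Lemma 5.3 yields
$$K_{E_1}(x)\lesssim\ell^{2k}\,\ell^{-k/2}\,\ell^{-k/2}\,r^{-1}=\ell^k/r.$$
By Lemma 2.3, $\mathfrak c(E_1)\lesssim\ell^kr^{-1}\log\ell\lesssim\ell^k$. Adding the estimates for $E_0$ and $E_1$ completes the proof. $\square$

**Remark 5.5.** The parity of $d$ enters only through the complex structure used in Lemma 5.1 and in (5.5). Such a structure does not exist on $\mathbb R^k$ for odd $k$, and this is the reason for the second degree in Theorem 4.3.

## 6. Expansion and approximation of isotropic Gaussian random fields

Let us return to the expansion (2.1). Lang and Schwab (2015) truncate it after complete degrees, where the addition theorem makes the variance of the error constant on the sphere. Adaptive and sparse methods keep more general sets of terms. With the usual basis, omitting a single zonal harmonic already produces an error whose largest pointwise variance is $h(\ell,d)$ times its mean variance. The basis of Theorem 5.4 removes this effect.

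**Corollary 6.1.** *Let $d\ge4$ be even, and let $T$ be a centered isotropic GRF on $\mathbb S^{d-1}$ with an arbitrary angular power spectrum. Expand $T$ in the basis of Theorem 5.4. For any set $\Lambda$ of indices, let $T^\Lambda$ be the corresponding partial sum of (2.1). Then*
$$\sup_x\mathbb E|T(x)-T^\Lambda(x)|^2\le C_d^2\;\mathbb E\|T-T^\Lambda\|_2^2.$$

*Proof.* The variance at $x$ is $\sum_{(\ell,m)\notin\Lambda}A_\ell S_{\ell m}(x)^2$, and the expectation on the right is $\sum_{(\ell,m)\notin\Lambda}A_\ell$. $\square$

By a *representation* of $T$ we mean a series $\sum_jX_j\psi_j$ with independent standard normal $X_j$ and bounded functions $\psi_j$ that has the law of $T$. For regularly decaying spectra, localized representations were constructed by Bachmayr and Djurdjevac (2023). Our last result identifies the best possible summability of the maximum norms. In odd dimension it needs no assumption on the spectrum.

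**Theorem 6.2.** *Let $T$ be a centered isotropic GRF on $\mathbb S^{d-1}$, and let $0<p\le2$. Every representation of $T$ satisfies*
$$\sum_j\|\psi_j\|_\infty^p\ge\sum_{\ell=0}^\infty h(\ell,d)A_\ell^{p/2}.\tag{6.1}$$
*The reverse inequality holds up to a constant factor, for one representation and all $p$, in each of the following cases.*

1. *The number $d\ge4$ is even. The representation is the Karhunen–Loève expansion in the basis of Theorem 5.4, and the factor is $C_d^p$.*
2. *We have $d=3$, and $|A_{\ell+2}^{1/2}-A_\ell^{1/2}|\le C_0(\ell+1)^{-1/2}A_\ell^{1/2}$ for all $\ell$ and some constant $C_0$. The factor depends on $C_0$.*

*Proof.* Every representation satisfies $Q=\sum_j\psi_j\otimes\psi_j$. For $p\le2$, the map $A\mapsto\operatorname{Tr}A^{p/2}$ is subadditive on nonnegative operators [McCarthy (1967)]. Hence $\operatorname{Tr}Q^{p/2}\le\sum_j\|\psi_j\|_2^p$, which implies (6.1).

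Case 1 follows directly from Theorem 5.4. In case 2, let $(f_j)$ be the basis of Theorem 4.3 and set $\psi_j:=Q^{1/2}f_j$, which gives a representation of $T$. Let $f_j\in\mathcal H_\ell\oplus\mathcal H_{\ell+2}$, and let $f_j^+$ be its component in $\mathcal H_{\ell+2}$. Then
$$\psi_j=A_\ell^{1/2}f_j+(A_{\ell+2}^{1/2}-A_\ell^{1/2})f_j^+,\qquad\|f_j^+\|_\infty\le\sqrt{2\ell+5}.$$
So $\|\psi_j\|_\infty\lesssim(1+C_0)A_\ell^{1/2}$, and we sum over the $4\ell+6$ functions of each pair of degrees. $\square$

Case 2 includes the spectra $A_\ell=(\ell+1)^{-\alpha}$, $\alpha>2$, that are simulated in Lang and Schwab (2015). For these, a representation with $p$-summable maximum norms exists if and only if $p>4/\alpha$, within the range $p\le2$.
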